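\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\large \bf On non-collapsed eternal solutions of the K\"ahler-Ricci flow}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct a complete eternal solution of the K\"ahler-Ricci flow in complex dimension two which has bounded curvature, is non-collapsed at all scales, and is not a soliton. It has Euclidean volume growth, and its scalar curvature is positive and attains its space-time maximum. Thus, in every complex dimension $n\ge2$, a non-collapsed Type II singularity model need be neither Ricci-flat nor self-similar. The solution is a limit of dilations of smooth flows on the blow-up of ${\bf CP}^2$ which come arbitrarily close to performing a flip.
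\end{abstract}

\section{Introduction}

Hamilton's analysis of singularities of the Ricci flow [14] depends on the rigidity of eternal solutions. If such a solution has bounded positive curvature operator and its scalar curvature attains its maximum, then it is a steady soliton [13]. Cao [6] proved the K\"ahler version, for nonnegative bisectional curvature and positive Ricci curvature. In [7] he combined it with dimension reduction to show that, in complex dimension two, a Type II singularity model with nonnegative bisectional curvature cannot have Euclidean volume growth. Ni [22] extended this to all dimensions. By Deng-Zhu [10] and Li [20], such a model cannot even be non-collapsed.

Limits of dilations of a general flow satisfy no curvature sign condition of this kind, but they are always non-collapsed [23]. So one would like to know how much rigidity follows from non-collapsing alone. In real dimension three, every non-collapsed eternal solution with bounded curvature is a soliton, by Brendle [5]. In the K\"ahler case, Jian and Song [16] recently proved the bound $R\le C/(T-t)$, conjectured in [17], at every finite time singularity on a compact manifold. Hence every eternal limit of dilations at such a singularity is Ricci-flat. These results all point to a Liouville theorem, saying that a non-collapsed eternal solution of the K\"ahler-Ricci flow is Ricci-flat, or at least a soliton. In this paper we show that there is no such theorem.

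We normalize the flow as
\begin{equation}
\partial_t g=-2\,\Ric,\qquad\mbox{that is,}\qquad \partial_t\omega=-2\rho, \tag{1}
\end{equation}
where $\omega$ is the K\"ahler form and $\rho$ the Ricci form. The scalar curvature $R$, the Laplacian $\Delta$ and all norms are the Riemannian ones.\\

\noindent{\bf Definition} A {\em Type II singularity model} is a complete solution of (1) on $-\infty<t<\infty$ with bounded curvature, such that $R\le1$ with equality at some point at $t=0$. It is {\em non-collapsed} if Perelman's entropy $\mu(g(t),\tau)$ is bounded below independently of $t$ and of $\tau>0$.\\

This is the definition of [7] without the condition on the bisectional curvature. Recall from [23, 18] that, in complex dimension $n$, a lower bound for $\mu(g,\tau)$ on $0<\tau\le r^2$ gives a constant $\kappa>0$ with
\begin{equation}
\mathrm{Vol}\,B(o,r)\ge\kappa r^{2n}\qquad\mbox{whenever } R\le r^{-2}\mbox{ on }B(o,r). \tag{2}
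\end{equation}
Our main result is the following.\\

\noindent{\bf Theorem 1.1} {\em There is a non-collapsed Type II singularity model $(M,g(t))$ of complex dimension two with the following properties:
\begin{enumerate}
\item[(i)] $0<R\le C/(1+|t|)$ for all $t$, and $|\Rm|\le C/(1+t)$ for $t\ge0$;
\item[(ii)] for each $t$ there is $c>0$ such that every ball of radius $r$ in $(M,g(t))$ has volume at least $cr^4$;
\item[(iii)] $M$ contains no compact complex curve.
\end{enumerate}
In particular $g(t)$ is not Ricci-flat and is not a soliton.}\\

The last assertion follows from (i), because $\sup R$ is constant in time on a steady soliton and blows up in finite time, forwards or backwards, on a shrinking or expanding one with $R>0$. Taking products with ${\bf C}^{n-2}$ gives\\

\noindent{\bf Corollary 1.1} {\em In every complex dimension $n\ge2$ there is a non-collapsed Type II singularity model with Euclidean volume growth which is not a soliton.}\\

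We know of no earlier non-collapsed eternal solution, other than solitons, in real dimension four, nor of a K\"ahler one in any dimension. By [16], our solution cannot arise from the singularity of a single compact flow. It arises from a family of compact flows, at a time when all of them are smooth:\\

\noindent{\bf Theorem 1.2} {\em Let $X$ be the blow-up of ${\bf CP}^2$ at a point. For small $\eps>0$ there are solutions $g_\eps(t)$ of (1) on $X\times[-1,\frac14)$, whose K\"ahler classes do not depend on $\eps$, with the following properties. At $t=-1$ the Ricci curvature and the diameter are bounded uniformly in $\eps$. There are constants $C,\delta>0$, independent of $\eps$, such that
\[ R\le C/|t|\quad\mbox{on } X\times[-\tfrac12,\delta],\qquad\mbox{but}\qquad \lim_{\eps\to0}\ \max_{X\times[-1/2,\delta]}R=\infty. \]}

So the constant in the theorem of Jian and Song cannot be bounded in terms of the K\"ahler class, the entropy, the diameter and the Ricci curvature of the initial metric.\\

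\noindent{\bf Remark}: The family is suggested by the following picture, which is not used in the proofs. The surface $X$ degenerates to the blow-up of the weighted projective plane ${\bf P}(1,1,4)$ at a smooth point. This orbifold contains a $K$-negative curve through its singular point. At $t=0$ the curve is contracted and is replaced by the $K$-positive $(-3)$-curve of the Hirzebruch surface ${\bf F}_3$. Neither curve deforms to $X$, so the flows on $X$ follow this flip without becoming singular. Flips of this kind are due to Mori [21] and were studied by Hacking-Tevelev-Urz\'ua [12]. The same class of quotient singularities has to be excluded from tangent flows in [9]. Deruelle and Ozuche [11] have constructed ancient and immortal Ricci flows with Ricci-flat bubbles by gluing.\\

\noindent{\bf Remark}: We expect $M$ to be the affine surface $X\setminus Q$ of Section 3, and $g(t)$ to run from an orbifold shrinking soliton to an expanding soliton on ${\cal O}(-3)$. We do not prove either statement.

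\section{A scalar curvature estimate for the K\"ahler-Ricci flow}

For one flow approaching its singular time, a bound of the form below is the theorem of [16]. We need a constant which survives a degeneration of the initial metric, and we need the bound on both sides of $t=0$, so we give a direct proof. We write $\omega_{FS}=\ddb\log|Z|^2$.\\

\noindent{\bf Theorem 2.1} {\em Let $\omega(t)$, $-1\le t\le T$, with $0<T\le\frac12$, solve (1) on a compact complex manifold $X^n$. Let $\pi:X\to{\bf CP}^N$ be a holomorphic embedding such that $\theta=\pi^*\omega_{FS}$ lies in the class $[\omega(0)]$. Suppose that at $t=-1$
\[ |\Ric|\le A,\qquad \mathrm{diam}\le A,\qquad \mathrm{Vol}\ge A^{-1},\qquad \theta\le A\omega. \]
Then there are $\delta\in(0,T]$ and $C$, depending only on $n,A,T$, such that $\theta\le C\omega$ on $X\times[-1,\delta]$ and $R\le C/|t|$ on $X\times[-\frac12,\delta]$.}\\

The idea is to bound a primitive of the exact form $\omega+2t\rho-\theta$, choosing a new gauge at each scale. The choice is controlled by the following lemma.\\

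\noindent{\bf Lemma 2.2} {\em Let $d\nu=e^{-f}d\mathrm{vol}$ be a smooth probability measure on a closed Riemannian manifold. Let $\sigma>0$ and $S=\Ric+\nabla^2f-g/(2\sigma)$. If a $1$-form $a$ is orthogonal in $L^2(\nu)$ to all exact forms, then
\[ \|a\|_{L^1(\nu)}\le\sqrt\sigma\,\big(1+2\|da\|^2_{L^2(\nu)}\big)+2\sigma\|S\|_{L^2(\nu)}\|a\|_{L^2(\nu)}. \]}

\noindent{\bf Proof}: Put $\lambda=(|a|^2+\sigma)^{1/2}$ and $b=a/\lambda$. Since $a$ is co-closed with respect to $\nu$, the weighted Bochner formula gives
\[ \int(\Ric+\nabla^2f)(a,b)\,d\nu=\int\big(\langle da,db\rangle-\langle\nabla a,\nabla b\rangle\big)d\nu. \]
Let $F_{ij}=\nabla_ia_j-\nabla_ja_i$ and $\xi_i=F_{ij}b_j$, so that $\xi\perp a$. Let $P$ be the part of $\nabla a$ with values orthogonal to $a$. Since $\nabla_i\lambda=b_j\nabla_ia_j$ and $|b|\le1$,
\begin{align*}
\lambda\langle\nabla a,\nabla b\rangle&=|\nabla a|^2-|\nabla\lambda|^2\ge|P|^2,\\
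\lambda\langle da,db\rangle&=|da|^2-|\xi|^2-\langle\nabla_ba,\xi\rangle\le|da|^2-|\xi|^2+|P||\xi|.
\end{align*}
The integrand on the right of the Bochner formula is therefore at most $|da|^2/\sqrt\sigma$. Hence
\[ \frac1{2\sigma}\int\frac{|a|^2}\lambda\,d\nu\le\frac1{\sqrt\sigma}\int|da|^2d\nu+\int|S||a|\,d\nu, \]
and the lemma follows from $|a|\le|a|^2/\lambda+\sqrt\sigma$. \done

We recall three facts about the heat operator $\Box=\partial_t-\Delta$. Given a point $(o,t)$, let $d\nu_\sigma=(4\pi\sigma)^{-n}e^{-f}d\mathrm{vol}$ be the conjugate heat kernel measure based there, at time $t-\sigma$. Write $\|\cdot\|_{p,\sigma}$ for the norm of $L^p(\nu_\sigma)$ at that time. First, for any smooth $v$,
\begin{equation}
\frac d{d\sigma}\int v\,d\nu_\sigma=-\int\Box v\,d\nu_\sigma. \tag{3}
\end{equation}
Second, with $S$ as in Lemma 2.2, Perelman's monotonicity formula [23] gives
\begin{equation}
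2\int_0^{\tau}\sigma\|S\|_{2,\sigma}^2\,d\sigma\le-\mu(g(t-\tau),\tau). \tag{4}
\end{equation}
Third, by hypercontractivity ([2, Theorem 12.1], based on [15]),
\begin{equation}
\|v\|_{2,\sigma/2}\le\|v\|_{3/2,\sigma}\qquad\mbox{if } v\ge0 \mbox{ and }\Box v\le0. \tag{5}
\end{equation}

\noindent{\bf Proof of Theorem 2.1}: The hypotheses bound the Sobolev constant and the Green's function of $g(-1)$. By the maximum principle and the monotonicity of $\mu$, we have for all $t$
\begin{equation}
R\ge-C,\qquad \mu(g(t),\tau)\ge-C\quad(0<\tau\le\tfrac12). \tag{6}
\end{equation}

{\em Step 1: a bounded potential.} This step is standard (cf. [27]). The form $\eta=\omega+2t\rho$ lies in $[\theta]$ and satisfies $\partial_t\eta=2t\,\ddb R$. At $t=-1$ solve $\eta-\theta=\ddb u$ with $u$ of mean zero. There $\Delta u$ is bounded, so $|u|\le C$. Extend $u$ by $\partial_tu=2tR$. With $\beta=\mathrm{tr}_\omega\theta$ we get, at all times,
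\begin{equation}
\eta-\theta=\ddb u,\qquad \Box u=2\beta-2n. \tag{7}
\end{equation}
Thus $u\ge-C$. For $t\le0$ we also have $u\le C$, because $\partial_tu\le C$ by (6). The parabolic Schwarz lemma gives
\[ \Box\beta\le-\beta^{-1}|\nabla\beta|^2+C_0\beta^2 \]
with $C_0$ universal. So $\Box(\log\beta-C_0u)\le C_0(2n-\beta)$, and $\beta\le C$ on $[-1,0]$. Since $\Box\beta\le C_0\beta^2$, a bound $\beta\le C$ persists up to a definite time $\delta>0$. By (7), $|u|\le C$ on $[-1,\delta]$. Moreover $\Box\beta\le-C^{-1}|\nabla\beta|^2+C$. Hence by (3), for any base point at a time $t\le\delta$,
\begin{equation}
\int_0^{t+1}\|\nabla\beta\|_{2,\sigma}^2\,d\sigma\le C. \tag{8}
\end{equation}

{\em Step 2: evolution of primitives.} Fix $(o,t)$ with $-\frac12\le t\le\delta$ and $t\ne0$. Normalize $d^c$ by $dd^c=\ddb$, and for $0<\sigma\le\frac12$ put
\[ N(\sigma)=\inf_\chi\|d^cu-d\chi\|_{2,\sigma}, \]
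where $\chi$ runs over smooth functions. The infimum is attained by a form orthogonal to all exact forms. Given $\chi$ at time $t-\sigma$, extend it to later times by $\Box\chi=0$, and put $a=d^cu-d\chi$. The Hodge Laplacian $\Delta_H\ge0$ commutes with $d$ and $d^c$. So by (7) and the Bochner formula under Ricci flow,
\begin{equation}
\begin{gathered}
da=\eta-\theta,\qquad(\partial_t+\Delta_H)a=2d^c\beta,\\
\Box|a|^2\le-2|\nabla a|^2+2|a||\nabla\beta|.
\end{gathered} \tag{9}
\end{equation}
Write $a=a'+a''$, where $(\partial_t+\Delta_H)a'=0$ and $a''$ vanishes at time $t-\sigma$. Then $\Box|a'|\le0$ and $\Box|a''|\le|\nabla\beta|$; as usual, one justifies this by replacing $|\cdot|$ with $(|\cdot|^2+c^2)^{1/2}$ and letting $c\to0$. By (3), (8) and the Cauchy-Schwarz inequality, $|a''|\le C\sqrt\sigma$ pointwise on $X\times[t-\sigma,t]$. Applying (3) and (5) to $|a'|$, we obtain for $\sigma'\le\sigma$
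\begin{equation}
\|a\|_{2,\sigma'}\le\|a\|_{2,\sigma}+C\sqrt\sigma,\qquad \|a\|_{2,\sigma/2}\le\|a\|_{3/2,\sigma}+C\sqrt\sigma. \tag{10}
\end{equation}
In particular $N(\sigma')\le N(\sigma)+C\sqrt\sigma$. Next, (3) applied to $u^2$ gives $\int_0^{1/2}\|\nabla u\|^2_{2,\sigma}d\sigma\le C$. So $N(\sigma)\le C$ for some $\sigma\in[\frac14,\frac12]$, and therefore for all $\sigma\le\frac14$.

{\em Step 3: iteration over scales.} The function $I(\sigma)=\int R\,d\nu_\sigma$ satisfies $I'=-2\|\Ric\|^2_{2,\sigma}\le-I^2/n$. With (6) this gives, for $\tau\le\frac14$,
\begin{equation}
I(\tau)\le\frac n\tau,\qquad\int_\tau^{2\tau}\|\Ric\|^2_{2,\sigma}\,d\sigma\le\frac C\tau. \tag{11}
\end{equation}
Let $\sigma_k=4^k|t|/2$ for those $k\ge0$ with $\sigma_k\le\frac14$, and put $n_k=N(\sigma_k)/\sqrt{\sigma_k}$. For the largest such $k$ we have $n_k\le C$. For the others, Step 2 gives
\[ n_k\le2n_{k+1}+C. \]
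We improve this for most $k$. Put $e_k=\int_{2\sigma_k}^{4\sigma_k}\sigma\|S\|^2_{2,\sigma}d\sigma$, so that $\sum e_k\le C$ by (4) and (6). By (11) there is $\sigma\in[2\sigma_k,4\sigma_k]$ with
\[ \sigma\|\Ric\|_{2,\sigma}\le C,\qquad\sigma\|S\|_{2,\sigma}\le C\sqrt{e_k}. \]
Let $a$ realize $N(\sigma)$. Since $|t-\sigma|\le2\sigma$, we have $\|da\|_{2,\sigma}\le C$. Lemma 2.2 then gives $\|a\|_{1,\sigma}\le C\sqrt\sigma+C\sqrt{e_k}\,N(\sigma)$. By the inequalities of H\"older and Young,
\[ \|a\|_{3/2,\sigma}\le\|a\|_{1,\sigma}^{1/3}N(\sigma)^{2/3}\le\big(\tfrac18+Ce_k^{1/6}\big)N(\sigma)+C\sqrt\sigma. \]
Since $\sigma_k\le\sigma/2$ and $\sigma\le\sigma_{k+1}$, it follows from (10) that
\[ n_k\le\big(\tfrac14+Ce_k^{1/6}\big)n_{k+1}+C. \]
The coefficient is at most $\frac12$ except for a bounded number of indices, and for those we use the coefficient $2$. Hence $n_0\le C$.

{\em Step 4: conclusion.} Let $a$ realize $N(\sigma_0)$, and evolve it as in Step 2. By (10), $\|a\|_{2,\sigma}\le C\sqrt{\sigma_0}$ for $\sigma\le\sigma_0$. Then (3), (8) and (9) give $\int_0^{\sigma_0}\|\nabla a\|_{2,\sigma}^2d\sigma\le C\sigma_0$. Writing $s$ for the time variable, we have
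\[ \Box(s^2R)=\tfrac12|g+2s\,\Ric|^2-n\le C|\nabla a|^2+C, \]
because $g+2s\,\Ric$ is the symmetric tensor associated with $\eta=\theta+da$. By (3) and (11),
\[ t^2R(o,t)\le(t-\sigma_0)^2I(\sigma_0)+C\sigma_0\le C|t|. \]
This completes the proof of Theorem 2.1. \done

\section{A degenerating family of flows and Ricci-flat surfaces}

From now on $X$ is the blow-up of ${\bf CP}^2$ at $[1:0:0]$, with homogeneous coordinates $Z=(x,y,z)$. Let $E$ be the exceptional curve and $L$ the class of a line, so that $c_1(X)=3L-E$. Put $q=2xy+z^2$. Let $Q$ and $D$ be the strict transforms of $\{q=0\}$ and $\{z=0\}$.

The group ${\bf C}^*$ acts on $X$ by $[x:y:z]\mapsto[\lambda x:\lambda^{-1}y:z]$. Its fixed points, with their weights, are
\[ \begin{array}{ll} p_0=[0:1:0]:\ (1,2),\qquad & p_1=[0:0:1]:\ (1,-1),\\ p_2=D\cap E:\ (1,-2), & p_3=Q\cap E:\ (-1,-1).\end{array} \]
The remaining points of $D$ have isotropy group ${\bf Z}_2$, and all other points have trivial isotropy. For a K\"ahler metric on $X$ we put
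\[ h=|d(x/z)\wedge d(y/z)|\,(p_1). \]

For $\eps>0$ let $w=q/\eps$. The conics through $[1:0:0]$ define an embedding
\[ \pi_\eps=[w:xz:y^2:yz:z^2]:X\to{\bf CP}^4, \]
and $\theta_\eps=\pi_\eps^*\omega_{FS}$ lies in $2\pi(2L-E)$. Below, constants $c$ and $C$ do not depend on $\eps$.\\

\noindent{\bf Proposition 3.1} {\em For small $\eps$ there is an $S^1$-invariant K\"ahler form $\omega_\eps\in2\pi(8L-3E)$ with}
\[ |\Ric|\le C,\qquad\mathrm{diam}\le C,\qquad\theta_\eps\le\omega_\eps,\qquad h\ge c\,\eps^{-1/2}. \]

\noindent{\bf Proof}: Let $s=|Z|^2/|w|$. Choose a smooth function $G(s)$ with positive first and second derivatives with respect to $\log s$, such that $G=\sqrt s$ for $s\le1$ and $G=\frac12\log(1+s^2)+\mathrm{const}$ for $s\ge2$. Let $\chi(s)$ be a cutoff function equal to $1$ for $s\le\frac14$ and to $0$ for $s\ge\frac12$. Put
\[ \alpha_\eps=\ddb\,G(s+\eps\chi(s)),\qquad\omega_\eps=3\theta_\eps+2\alpha_\eps. \]
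For $s\ge2$ we have $\alpha_\eps=\frac12\ddb\log(|w|^2+|Z|^4)$. So $\alpha_\eps$ extends to a smooth form on ${\bf CP}^2$ in the class $2\pi L$, and $\omega_\eps$ is in the stated class. Both forms are $S^1$-invariant.

Regard $X$ as the blow-up at $[1:0:0:0]$ of the surface $\{q=\eps w\}$ in ${\bf P}(1,1,1,2)$. On the compact region $s\ge\frac18$, these surfaces and the forms $\theta_\eps$ and $\alpha_\eps$ vary smoothly with $\eps$, up to and including $\eps=0$. Before blowing up, $\alpha_0$ is K\"ahler on this region. This is clear for $s\ge2$. Where $w\ne0$, put $w=1$ and $Z=(\zeta_1^2,-\zeta_2^2,\sqrt2\zeta_1\zeta_2)$; then $s=|\zeta|^4$, and $G(|\zeta|^4)$ is strictly plurisubharmonic. After blowing up, $\alpha_0$ degenerates only in the directions tangent to $E$. The form $\theta_0\ge0$ is positive in these directions, since $\pi_0$ maps $E$ isomorphically to a line. So on $s\ge\frac18$ and for small $\eps$, we have $\alpha_\eps\ge0$, and $\omega_\eps$ is K\"ahler with uniformly bounded geometry and diameter.

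In the chart $w=1$, the region $s\le\frac14$ is the quotient by $\pm1$ of $\{q=\eps,\ |Z|^2\le\frac14\}$. There $\alpha_\eps=\ddb(|Z|^2+\eps)^{1/2}$ is the Ricci-flat Eguchi-Hanson metric [24]. It is isometric, through $Z\mapsto Z/\sqrt\eps$, to a part of $\sqrt\eps$ times one fixed asymptotically conical metric. So with $\ell=(|Z|^2+\eps)^{1/4}$, and with respect to $\alpha_\eps$, we have $|\nabla^kZ|\le C_k\ell^{2-k}$. Since
\[ \theta_\eps=\ddb\log(1+|xz|^2+|y|^4+|yz|^2+|z|^4), \]
it follows that $|\nabla^k\theta_\eps|\le C_k\ell^{6-k}$. Therefore $\omega_\eps$ is uniformly equivalent to $\alpha_\eps$ on this region, and its Ricci form $-\ddb\log(\omega_\eps^2/\alpha_\eps^2)$ is bounded. The diameter bound follows as well. The functions $x/z$ and $y/z$ are invariant under the scaling, which gives the bound on $h$. \done

Let $g_\eps(t)$ be the solution of (1) equal to $\omega_\eps$ at $t=-1$. Its class is
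\begin{equation}
[\omega_\eps(t)]=2\pi\big((2L-E)-2t(3L-E)\big). \tag{12}
\end{equation}
This class is K\"ahler for $t<\frac14$, so the solution exists on $[-1,\frac14)$ by [25]. It is $S^1$-invariant. Theorem 2.1 applies with $T=\frac18$, so (6) and the conclusions of that theorem hold uniformly in $\eps$. We fix the resulting $\delta$.

The points $\pi_\eps(p_1)$ tend to $[1:0:0:0:0]$, while $\pi_\eps(Q)$ lies in the hyperplane $w=0$. Also $\partial_t\log h=R/2\ge-C$. Hence, for $-1\le t\le t'\le\delta$,
\begin{equation}
d_t(p_1,Q)\ge c,\qquad h(t')\ge c\,h(t). \tag{13}
\end{equation}

Let $V$ be the generator of the $S^1$-action, and let $m$ be its moment map at time $t$, with the sign for which $m$ increases along the orbits of ${\bf R}_+\subset{\bf C}^*$. Across an invariant sphere of area $2\pi A$ which is rotated with weight $k$, the function $m$ changes by $kA$. Apply this to the line $\{x=0\}$, which joins $p_0$ to $p_1$, and to $D$, which joins $p_0$ to $p_2$. By (12), $m(p_1)-m(p_0)=2-6t$ and $m(p_2)-m(p_0)=2(1-4t)$. Therefore
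\begin{equation}
\max_Dm=m(p_2)=m(p_1)-2t. \tag{14}
\end{equation}
Thus $D$ meets the level set $\Sigma=\{m=m(p_1)\}$ for $t\le0$, and misses it for $t>0$.

The function $W=z^2/q$ is holomorphic and ${\bf C}^*$-invariant on $X\setminus Q$. Its fibres over values other than $0$ and $1$ are single orbits. The fibre over $1$ is a chain of two orbits joined at $p_1$. The fibre over $0$ is $(D\cup E)\setminus Q$, a chain of two orbits joined at $p_2$. The function $m$ is strictly monotone along each orbit of ${\bf R}_+$ and along both chains. So {\em $W$ is injective on $(\Sigma\setminus Q)/S^1$}.\\

\noindent{\bf Lemma 3.2} {\em Suppose that $|\Rm|\le r^{-2}$ on $X$ at a time $t\le\delta$, where $r\le1$. Then on a ball $B=B_t(p_1,cr)$ the following hold:
\begin{enumerate}
\item[(a)] $|W-1|\le Cr^2h(t)$ on $B$;
\item[(b)] $W$ takes every value within $C^{-1}r^2h(t)$ of $1$ on $\Sigma\cap\frac12B$;
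\item[(c)] if $t=0$, then $h(0)\le Cr^{-2}$.
\end{enumerate}}

\noindent{\bf Proof}: By (2) and (6), the injectivity radius is at least a fixed multiple of $r$. So there are holomorphic coordinates $(z_1,z_2)$ centred at $p_1$, on a polydisc of radius $c_1r$, in which the metric is uniformly equivalent to the Euclidean one (see e.g. [26]). After a linear change, averaging over $S^1$ and decreasing $c_1$, we may assume that they have weights $(1,-1)$ and that $|dz_1\wedge dz_2|=1$ at $p_1$. By (13) we may also assume that the polydisc misses $Q$. Then $W=\phi(z_1z_2)$ with $\phi$ holomorphic. Since $W=(1+2xy/z^2)^{-1}$, we have $\phi(0)=1$ and $|\phi'(0)|=2h(t)$.

The function $m-m(p_1)$ is comparable to $|z_1|^2$ on the first axis and to $-|z_2|^2$ on the second, and its gradient is at most $C(|z_1|+|z_2|)$. Hence for $|\zeta|<c_2r^2$ the curve $z_1z_2=\zeta$ meets $\Sigma$ at a point with $|z_1|+|z_2|\le C|\zeta|^{1/2}$. Different values of $\zeta$ give different $S^1$-orbits, so $\phi$ is univalent on $|\zeta|<c_2r^2$. Choose $c$ so that $B$ lies in the polydisc and $|z_1z_2|<c_2r^2/2$ on $B$. Then (a) is Koebe's growth theorem, and (b) is Koebe's one-quarter theorem on a smaller disc.

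At $t=0$, (14) shows that $p_2$ is the only zero of $W$ on $\Sigma$. But $p_1$ is the only fixed point in $B$. So $W\ne0$ on $\Sigma\cap B$, and (c) follows from (b). \done

Finally we collect what we need about Ricci-flat surfaces.\\

\noindent{\bf Proposition 3.3} {\em Let $Y$ be a complete non-flat Ricci-flat K\"ahler surface with Euclidean volume growth.
\begin{enumerate}
\item[(a)] {\rm([1, 3, 8])} The group $\pi_1(Y)$ is finite, and the universal cover $\tilde Y$ is an ALE hyperk\"ahler manifold. In particular the curvature tends to zero at infinity.
\item[(b)] {\rm(Kronheimer [19])} $\tilde Y$ is diffeomorphic to the minimal resolution of ${\bf C}^2/\Gamma$ for a nontrivial finite subgroup $\Gamma\subset SU(2)$. Its three K\"ahler forms are not all exact.
\item[(c)] {\rm(Bielawski [4])} If $S^1$ acts effectively on $\tilde Y$ and preserves the three K\"ahler forms, then the hyperk\"ahler moment map induces a homeomorphism $\tilde Y/S^1\to{\bf R}^3$.
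\end{enumerate}}

\section{The proof of main results}

We fix a sequence $\eps_j\to0$, write $g_j=g_{\eps_j}$, and pass to subsequences without comment. The following lemma says that a Ricci-flat bubble cannot exist after time $0$, and that its size is controlled by $h$.\\

\noindent{\bf Lemma 4.1} {\em Let $t_j\in[-\frac12,\delta]$ and $K_j\to\infty$, with $|\Rm|\le4K_j$ on $(X,g_j(t_j))$. Suppose that $(X,K_jg_j(t_j),o_j)$ converges smoothly to a non-flat Ricci-flat manifold $Y$. Then along a subsequence}
\[ \limsup K_jt_j\le0\qquad\mbox{\em and}\qquad\liminf h_j(t_j)/K_j>0. \]

\noindent{\bf Proof}: The limit $Y$ is K\"ahler, and it has Euclidean volume growth by (2) and (6). So Proposition 3.3 applies. In particular $b_1(Y)=b_3(Y)=0$, and the intersection form of $Y$ is negative definite.

{\em Step 1: the topology of $Y$.} Suppose that $b_2(Y)>0$, and take an integral $2$-cycle in $Y$ with nonzero self-intersection. For large $j$ it gives a class in $H_2(X,{\bf Z})$ with the same self-intersection, on which the integrals of $\rho$ and of $\omega_j(t_j)$ tend to zero. By (12) and integrality, this class is orthogonal to $3L-E$ and to $2L-E$ for large $j$. So it is zero, a contradiction. Thus $b_2(Y)=0$ and $Y$ has Euler characteristic $1$. Since $b_2(\tilde Y)>0$, the group $\pi_1(Y)$ is nontrivial.

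{\em Step 2: the circle action.} Divide $V$ by the value of $|V|+|\nabla V|$ at $o_j$ in the dilated metric. These Killing fields converge to a nonzero holomorphic Killing field $V_\infty$ on $Y$. Its lift to $\tilde Y$ satisfies ${\cal L}_{V_\infty}\Omega=ik\,\Omega$ for a constant $k$, where $\Omega$ is the parallel holomorphic volume form. The K\"ahler form of $\tilde Y$ is exact, because $b_2(Y)=0$. If $k\ne0$, then $\Omega$ is exact too, contrary to Proposition 3.3(b). So $V_\infty$ preserves all three K\"ahler forms.

The isometry group of $Y$ is compact, since it preserves the compact set on which $|\Rm|$ is maximal. As the Euler characteristic is nonzero, $V_\infty$ has a zero. At any zero, $\nabla V_\infty$ is a nonzero element of $\mathfrak{su}(2)$. So the zero is nondegenerate, and it is a limit of zeros of $V$ whose two weights have ratio tending to $-1$. The only such fixed point in $X$ is $p_1$. Thus $V_\infty$ has exactly one zero $p_\infty$, which is the limit of $p_1$. Since $|\nabla V|(p_1)$ is a fixed constant, the normalizing factors are bounded above and below.

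We may therefore assume that $V$ itself converges to $V_\infty$. Then the circle actions converge to an effective circle action on $Y$, and $K_j(m-m(p_1))$ converges to its moment map $m_\infty$, with $m_\infty(p_\infty)=0$.

{\em Step 3: an exceptional orbit.} The action has a fixed point, so it lifts to $\tilde Y$, and the lift commutes with $\pi_1(Y)$. Identify $\tilde Y/S^1$ with ${\bf R}^3$ by Proposition 3.3(c), with $m_\infty$ as the first coordinate. The group $\pi_1(Y)$ preserves $m_\infty$ and multiplies $\Omega$ by constants of modulus one. So it acts by isometries on the plane $\{m_\infty=0\}$, and being finite it fixes a point of that plane. The corresponding $S^1$-orbit in $\tilde Y$ is preserved by $\pi_1(Y)$, which is nontrivial and acts freely. Hence this orbit is a circle, and its image in $Y$ consists of points with nontrivial finite isotropy. Let $y_\infty$ be one of them. We also see that the level set $\{m_\infty=0\}$ in $Y$ is connected.

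Taking centres of mass of orbits of the isotropy group of $y_\infty$, we find points $y_j\to y_\infty$ of $X$ which are fixed by this group and at which $V\ne0$. Such points lie on $D$. By (14),
\[ 2K_jt_j\le K_j\big(m(p_1)-m(y_j)\big)\longrightarrow-m_\infty(y_\infty)=0. \]
This is the first assertion.

{\em Step 4: the size of the bubble.} Apply Lemma 3.2 with $r=(4K_j)^{-1/2}$, and put
\[ F_j=\frac{W-1}{r^2h_j(t_j)}. \]
In the dilated metrics the balls $B$ have a fixed radius, and by (13) the curve $Q$ goes off to infinity. We have $|F_j|\le C$ on $B$. By Lemma 3.2(b) and the injectivity of $W$ on $(\Sigma\setminus Q)/S^1$, we have $|F_j|\ge C^{-1}$ on $\Sigma\setminus(Q\cup\frac12B)$.

We claim that $F_j(y_j)$ is bounded. This is clear if $y_\infty$ lies in the limit of the closed balls $\frac34B$. Otherwise, join the boundary of that limit ball to $y_\infty$ by a path in $\{m_\infty=0\}$ which stays outside its interior. Along the path $\nabla m_\infty\ne0$. So it has a connected open neighbourhood $U$ such that, for large $j$, every point of $U$ is joined by a short gradient line of $m$ to a point of $\Sigma\setminus(Q\cup\frac12B)$. The function $W$ is constant on gradient lines. Hence $\log(C|F_j|)$ is a nonnegative harmonic function on $U$. It is bounded at the initial point of the path, and the claim follows from the Harnack inequality.

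Since $W(y_j)=0$, the claim says that $r^2h_j(t_j)$ is bounded below. This is the second assertion. \done

\noindent{\bf Proof of Theorems 1.1 and 1.2}: We begin with an observation. Suppose that $t_j\le\delta$ and $K_j=|\Rm|(o_j,t_j)\to\infty$, and that
\begin{equation}
\begin{gathered}
t_j-K_j^{-1}\ge-\tfrac12,\qquad K_j|t_j|\to\infty,\\
|\Rm|\le2K_j\quad\mbox{on } X\times[t_j-K_j^{-1},t_j].
\end{gathered} \tag{15}
\end{equation}
By (2), (6) and Hamilton's compactness theorem, the flows dilated by $K_j$ about $(o_j,t_j)$ converge on this interval to a non-flat limit. By Theorem 2.1 and (6), the limit has $R\equiv0$. Since $\Box R=2|\Ric|^2$, it is Ricci-flat. Lemma 4.1 then shows that
\begin{equation}
t_j<0\qquad\mbox{and}\qquad h_j(t_j)\ge cK_j \tag{16}
\end{equation}
along a subsequence, for some $c>0$.

As a first consequence,
\begin{equation}
t\,|\Rm|\le C\qquad\mbox{on } X\times[0,\delta], \tag{17}
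\end{equation}
uniformly in $j$. Otherwise the maximum points of $t|\Rm|$ would satisfy (15) with $t_j>0$, contrary to (16).

Next we choose the scale. Let
\[ \Lambda_j=\max_{X\times[-1/2,\delta]}(t+\tfrac12)|\Rm|, \]
attained at $(o_j,t_j)$, and put $K_j=|\Rm|(o_j,t_j)\ge\Lambda_j$. By Lemma 3.2(c), (13) and Proposition 3.1,
\begin{equation}
1+\max_X|\Rm|(\cdot,0)\ge c\,h_j(0)\ge c\,\eps_j^{-1/2}. \tag{18}
\end{equation}
So $\Lambda_j\to\infty$. We claim that there are points $(o_j',t_j')$ with
\begin{equation}
|\Rm|(o_j',t_j')\ge c\Lambda_j,\qquad\Lambda_j|t_j'|\le C. \tag{19}
\end{equation}
If $K_j|t_j|$ is bounded, take $(o_j,t_j)$. Otherwise (15) holds along a subsequence, because $K_j(t_j+\frac12)=\Lambda_j\to\infty$. Then (16) and (13) give $h_j(0)\ge c\Lambda_j$. By (18) we can take $t_j'=0$, with $o_j'$ a maximum point of $|\Rm|(\cdot,0)$. This proves the claim.

On $X\times[-\frac14,\delta]$ we have $|\Rm|\le4\Lambda_j$. So the pointed flows $(X,\Lambda_jg_j(t/\Lambda_j),o_j')$ converge to a complete eternal solution of (1) with bounded curvature. It is non-flat by (19), and it has $R\ge0$ by (6). Suppose that $R\equiv0$. Then the limit is Ricci-flat, hence static, so its slice at time $1$ is non-flat. Lemma 4.1, applied with $\Lambda_j$ in place of $K_j$ and $\Lambda_j^{-1}$ in place of $t_j$, gives $1\le0$. This contradiction shows that $R\not\equiv0$. Consequently
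\[ R_j:=\max_{X\times[-1/2,\delta]}R\ge c\Lambda_j\to\infty. \]
Since the sequence $\eps_j$ was arbitrary, this proves Theorem 1.2; its other assertions are Proposition 3.1, (12) and Theorem 2.1.

By Theorem 2.1, the maximum $R_j$ is attained at a time of absolute value at most $C/\Lambda_j$. In particular $R_j$ is comparable to $\Lambda_j$. Dilate by $R_j$ about such a maximum point, and let $(M,g(t))$ be the limit. It is a complete eternal solution with bounded curvature, and $R\le1$ with equality at the base point at $t=0$. The entropy bound (6) is scale invariant and passes to the limit for all $\tau>0$, as one sees with compactly supported test functions. So $(M,g(t))$ is a non-collapsed Type II singularity model. The strong maximum principle gives $R>0$. The time origin has moved only a bounded amount after dilation, so Theorem 2.1 and (17) give the upper bounds in (i).

To prove (ii), it suffices to treat $t=0$ and $r\ge1$. Indeed, any two time slices are bi-Lipschitz equivalent, and small balls are covered by (2). At time $r^2$, (i) and (2) show that $B_{r^2}(o,r)$ has volume at least $cr^4$. Since $R>0$, the same set has larger volume at time $0$. By (i) and the distance distortion estimate [23, Lemma 8.3], $d_0\le d_{r^2}+Cr$. So this set lies in $B_0(o,(C+1)r)$, which proves (ii).

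Finally, suppose that $M$ contains a compact curve. Its area is an affine function of $t$ which is positive for all $t$. The area is therefore constant, and $c_1(M)$ vanishes on the curve. For large $j$ the curve gives an integral class in $X$ which is orthogonal to $3L-E$, and on which the integral of $\omega_j$ is positive and tends to zero. By (12) this integral lies in $2\pi{\bf Z}$, a contradiction. This proves (iii) and completes the proof of Theorem 1.1. \done

\end{document}
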